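\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathrm{E}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\wt}{\widetilde}
\newcommand{\tp}{\mathsf{T}}

\begin{document}

\title{Bulk scaling limit of tensor Gaussian ensembles and\\
Wigner--Dyson statistics of random many-body Hamiltonians}
\author{Claude}
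\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A tensor Gaussian ensemble is a sum of independent GUE or GOE matrices, each acting on only some sites of a quantum system of total dimension $N$. Such Hamiltonians are expected to have Wigner--Dyson level statistics. We prove this at every fixed bulk energy, provided that every site interacts and every term acts on a factor of dimension at least $N^{1/2+\varepsilon}$. The result covers the nearest-neighbour chain of three sites of large dimension, and systems of qubits whose interactions involve any fixed fraction greater than one half of the sites. The Hamiltonian may depend on as few as $N^{1+\varepsilon}$ random variables. We also prove that all bulk eigenvectors are asymptotically maximally entangled across the cuts defined by the interactions.
\end{abstract}

\section{Introduction}\label{s:1}

Tensor Gaussian ensembles are random Hamiltonians in which each interaction involves a prescribed set of sites. Let $q_1,\dots,q_L\ge2$, $N=q_1\cdots q_L$, and $\C^N=\C^{q_1}\otimes\cdots\otimes\C^{q_L}$. Let $\cE$ be a family of subsets of $\{1,\dots,L\}$. For $e\in\cE$ put $D_e=\prod_{v\in e}q_v$ and $n_e=N/D_e$. We take independent $D_e\times D_e$ matrices $X_e$, all GUE ($\beta=2$) or all GOE ($\beta=1$), with off-diagonal variance $1/D_e$. The ensemble is
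\begin{equation}\label{H}
H=\sum_{e\in\cE}\sqrt{w_e}\;X_e\otimes I_{e^c},\qquad w_e\ge0,\quad \sum_e w_e=1 .
\end{equation}
The first example with a nontrivial geometry is the nearest-neighbour chain of three sites of dimension $q$:
\begin{equation}\label{chain}
H=\tfrac1{\sqrt2}\,(X_{12}\otimes I_3+I_1\otimes X_{23}),\qquad N=q^3 .
\end{equation}

Let $\lambda_1,\dots,\lambda_N$ be the eigenvalues of $H$, and let $\varrho(E)=\sqrt{4-E^2}/(2\pi)$. For $-2<E<2$, the bulk scaling at $E$ gives the point process
\[
\xi_E^N=\sum_{\mu=1}^N\delta_{N\pi\varrho(E)(\lambda_\mu-E)} .
\]
If a single term acts on all sites, then $\xi^N_E$ converges to the $\mathrm{Sine}_\beta$ process of intensity $1/\pi$. For $\beta=2$ this is the determinantal process with kernel $\sin(x-y)/\{\pi(x-y)\}$.

Whether these statistics persist when each interaction involves only part of the system is a basic question of many-body quantum chaos. It goes back to French--Wong and Bohigas--Flores \cite{FW,BF}. For random spin chains it was studied numerically and conjectured by Keating, Linden and Wells \cite{KLW}.

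The rigorous results on \eqref{H} and its relatives known to us concern the macroscopic scale. The density of states and asymptotic freeness are treated in \cite{ES,ML,CC}. Strong convergence is proved in \cite{CY,CGV}, the former by the method of \cite{BBH}. Resolvent approximations for another tensor model are given in \cite{FM}.

The microscopic theory, on the other hand, has required tensor factors of bounded size. Local laws for Kronecker matrices with coefficients of fixed dimension appear in \cite{AEKN,EKN}. Recently Guionnet, Huang and Wang \cite{GHW} proved bulk universality for fixed noncomposite polynomials of Wigner matrices, whose linearizations are of this kind. Universality for correlated matrices \cite{EKS} needs a covariance that is nondegenerate in every direction. None of this applies to \eqref{chain}. There each random entry is repeated $N^{1/3}$ times, and $H$ lies in a linear space of dimension at most $2N^{4/3}$.

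We allow $L$, $q_v$, $\cE$ and $w_e$ to depend on $N$. We assume that, for some fixed $0<\varepsilon\le1/2$ and $0<\gamma\le1$,
\begin{align}
&n_e\le N^{1/2-\varepsilon}&&\text{for all } e\in\cE,\label{size}\\
&\sum_{e\ni v}w_e\ge\gamma&&\text{for all sites } v.\label{cover}
\end{align}
Our first main result is the following.

\begin{theorem}\label{t:1}
Assume \eqref{size} and \eqref{cover}. Then, for $\beta=1,2$ and each $E\in(-2,2)$,
\[
\lim_{N\to\infty}\xi_E^N=\mathrm{Sine}_\beta
\]
in distribution with respect to the vague topology.
\end{theorem}

We turn to the eigenvectors. For a unit vector $\psi$, let $\rho^e_\psi=\Tr_e(\psi\psi^*)$ be its reduced density matrix on the sites outside $e$. This is an $n_e\times n_e$ matrix. An event holds \emph{with overwhelming probability} if its complement has probability $O(N^{-M})$ for every $M$.

\begin{theorem}\label{t:2}
Assume \eqref{size} and \eqref{cover}, and let $\mathcal I\subset(-2,2)$ be a compact interval. Then, with overwhelming probability, every unit eigenvector $\psi$ with eigenvalue in $\mathcal I$ satisfies
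\begin{equation}\label{purity}
n_e\Tr\big[(\rho^e_\psi)^2\big]\le1+N^{-\varepsilon/10}\qquad\text{for all }e\in\cE .
\end{equation}
In particular, $\rho_\psi^e$ is within $N^{-\varepsilon/20}$ of $I/n_e$ in trace norm, and its entropy is at least $\log n_e-N^{-\varepsilon/10}$.
\end{theorem}

\begin{itemize}
\item The chain \eqref{chain} satisfies the assumptions with $\varepsilon=1/6$ and $\gamma=1/2$. They also hold for $L\to\infty$ qubits with equal weights on all sets of $\lceil\sigma L\rceil$ sites, for any fixed $\sigma\in(1/2,1]$. A third example is given by two blocks of equal length that cover a chain of qubits and share a fixed, arbitrarily small fraction of it.

\item We prove both theorems under the more general assumptions (A1)--(A3) of Section~\ref{s:21}. These include Kronecker matrices $\sum_i a_i\otimes X_i$ whose coefficients have growing dimension, up to the power $1-\varepsilon$ of the dimension of the $X_i$.

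\item Some condition such as \eqref{cover} is necessary, because a site that does not interact makes every eigenvalue degenerate. Condition \eqref{size} says that each term has at least $N^{1+2\varepsilon}$ real parameters, slightly more than the number of eigenvalues. We do not expect it to be necessary. Our proof does not reach nearest-neighbour chains of four or more equal sites, and the conjecture of \cite{KLW} for long chains of qubits remains open.

\item We identify the limit by the theorem of Bourgade and Huang \cite{BH} on loop equations. The passage from a two-resolvent estimate and quantum unique ergodicity to these equations is also the route of \cite{GHW}. We follow resolvents along characteristics as in \cite{HL,SW}, and products of resolvents as in \cite{CEH}. Dominating the modulus of a resolvent by imaginary parts on many scales is a device from \cite{CES}. The new part is a closed system of estimates that is uniform in the growing dimensions $n_e$.
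\end{itemize}

Part of our argument parallels an idea of Kawamoto and Osada \cite{KO}. They split the drift of a GUE eigenvalue into a near part and a tail. They then show that the tail becomes a non-random constant that cancels the confining force, so the limit equation forgets the macro-position. If the $X_e$ perform Ornstein--Uhlenbeck motions and $\beta=2$, then the drift of $\lambda_\mu$ is
\[
\sum_{\nu\ne\mu}\frac{M_{\mu\nu}}{\lambda_\mu-\lambda_\nu}-\frac{\lambda_\mu}2,
\qquad
M_{\mu\nu}=\sum_e\frac{w_e}{D_e}\Tr\big(\rho^e_{\psi_\mu}\rho^e_{\psi_\nu}\big),
\]
where the $\psi_\mu$ are the eigenvectors. The interaction now depends on the eigenvectors, and the tail is a quadratic form of a random matrix. We show in \eqref{tail} that this matrix is a deterministic scalar in operator norm, which gives the same cancellation. We show in \eqref{near} that the near part reduces to the logarithmic interaction. The limit thus forgets the tensor structure as well as the macro-position. We use the dynamics only through its stationary form, Gaussian integration by parts.

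In \cite{KO} the tail is controlled by determinantal kernels, which are not available here. The straightforward bound on the noise loses a power of $n_e$ and stops far above the level spacing. We remove this loss by also controlling the \emph{opposite} partial trace of the resolvent, the one over $e^c$. The equation for a high moment of this partial trace closes by interpolation between Schatten norms.

Section~\ref{s:2} sets up the general model and reduces Theorem~\ref{t:1} to \eqref{tail} and \eqref{near}. Section~\ref{s:3} introduces the flow and collects deterministic estimates. Section~\ref{s:4} proves \eqref{tail} and \eqref{near}. Theorems~\ref{t:1} and~\ref{t:2} are concluded in Sections~\ref{s:5} and~\ref{s:6}.

\section{Preliminaries}\label{s:2}

We write $\tr=N^{-1}\Tr$ on $M_N=M_N(\C)$. The norm $\|\cdot\|_s$ is the unnormalized Schatten norm, and $\|\cdot\|=\|\cdot\|_\infty$. For a linear map on matrices, $\|\cdot\|_{s\to s}$ is the induced norm. By the Riesz--Thorin theorem for Schatten classes \cite{Simon}, its logarithm is convex in $1/s$.

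\subsection{Gaussian matrices with tensor structure}\label{s:21}

Let $\cE$ now be any index set with $|\cE|\le N$. For each $e\in\cE$ we fix a unitary identification $\C^N=\C^{n_e}\otimes\C^{D_e}$ and a Hermitian matrix $a_e\in M_{n_e}$. Both are real if $\beta=1$. A formula containing $e$ is read in the identification belonging to $e$. We denote by $\Tr_{e^c}$ and $\Tr_e$ the partial traces over $\C^{n_e}$ and $\C^{D_e}$, respectively. With $X_e$ as before, we consider
\begin{equation}\label{Hgen}
H=\sum_{e\in\cE}a_e\otimes X_e .
\end{equation}

Let $\cA_e=M_{n_e}\otimes I$. The orthogonal projection onto $\cA_e$ is $\cP_e[Y]=D_e^{-1}(\Tr_eY)\otimes I$. The projection onto the traceless part of $\cA_e$ is $\cP_e^\circ[Y]=\cP_e[Y]-(\tr Y)I$. Put
\[
V_e=a_e\otimes I,\qquad \cL_e[Y]=V_eYV_e,\qquad S=\sum_e\cP_e\cL_e\cP_e .
\]
We assume the following, with constants independent of $N$.

\medskip\noindent
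\textbf{(A1)} $n_e\le N^{1/2-\varepsilon}$ for all $e$.

\noindent
\textbf{(A2)} $\sum_eV_e^2=I$ and $\sum_e\|V_e\|^2\le C_0$.

\noindent
\textbf{(A3)} $\|S[Y]\|_2\le(1-\gamma)\|Y\|_2$ whenever $\tr Y=0$.

\medskip
The map $S$ is completely positive, self-adjoint and unital. Hence
\begin{equation}\label{split}
S[Y]=(\tr Y)I+S^\circ[Y],\qquad S^\circ=\sum_e\cP^\circ_e\cL_e\cP^\circ_e .
\end{equation}
Let $\cQ_e$ be a Hermitian basis of the traceless part of $\cA_e$ with $\tr(QQ')=\delta_{QQ'}$, and let $\cQ_e^+=\cQ_e\cup\{I\}$. Then
\begin{equation}\label{twirl}
\sum_{Q\in\cQ_e^+}QYQ=n_e\,I\otimes\Tr_{e^c}Y .
\end{equation}
For $Q\in\cQ_e$ we write $Q^\sharp=\cP_e^\circ[V_eQV_e]$.

Choose a Hermitian basis of $M_{D_e}$ that is orthonormal for $\Tr$ and whose elements $Z$ are real or purely imaginary. Let $\{A_\alpha\}$ list all the matrices $D_e^{-1/2}a_e\otimes Z$, $e\in\cE$. If $\beta=2$, put $\theta_\alpha=1$. If $\beta=1$, put $\theta_\alpha=2$ for real $Z$ and $\theta_\alpha=0$ for imaginary $Z$. Then, with independent standard Gaussian variables $b_\alpha$,
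\[
H=\sum_\alpha\sqrt{\theta_\alpha}\,b_\alpha A_\alpha,\qquad \sum_\alpha A_\alpha YA_\alpha=S[Y].
\]
We define $S'$ by $\sum_\alpha\theta_\alpha A_\alpha YA_\alpha=S[Y]+S'[Y]$. Thus $S'=0$ if $\beta=2$.

\begin{lemma}\label{l:id}
For all $Y,Y'\in M_N$,
\begin{equation}\label{cov}
\sum_\alpha\Tr(A_\alpha Y)\Tr(A_\alpha Y')
=\tr(YY')+\sum_e\sum_{Q\in\cQ_e}\tr(YQY'Q^\sharp).
\end{equation}
If $\beta=1$, then
\begin{equation}\label{Sprime}
NS'[Y]=Y^\tp+\sum_e\sum_{Q\in\cQ_e}Q^\sharp Y^\tp Q^\tp
=\sum_e\sum_{Q\in\cQ_e^+}V_eQV_e\,Y^\tp Q^\tp .
\end{equation}
\end{lemma}

\begin{proof}
Let $U$ run over a Hermitian basis of $M_N$ that is orthonormal for $\Tr$. Then $\sum_UUYU=(\Tr Y)I$ and $\sum_UUYU^\tp=Y^\tp$. So the left-hand side of \eqref{cov} equals $\sum_U\Tr(YUY'S[U])$. For $\beta=1$ we have $\theta_\alpha A_\alpha=A_\alpha+A_\alpha^\tp$, and therefore
\[
S'[Y]=\sum_\alpha A_\alpha YA_\alpha^\tp=\sum_US[U]Y^\tp U^\tp .
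\]
It remains to insert
\[
N\sum_UU\otimes S[U]=I\otimes I+\sum_e\sum_{Q\in\cQ_e}Q\otimes Q^\sharp
=\sum_e\sum_{Q\in\cQ_e^+}Q\otimes V_eQV_e ,
\]
which restates \eqref{split} and the definition of $S$.
\end{proof}

\subsection{Loop equations and matrix martingales}

We quote the following special case of \cite[Theorem 1.9]{BH}.

\begin{lemma}[\cite{BH}]\label{l:BH}
Let $\beta>0$ be rational. Let $s(\zeta)=c_N+\sum_{\mu=1}^N(x^N_\mu-\zeta)^{-1}$, where $c_N\in\R$ is deterministic and the $x^N_\mu$ are random real points. For $\zeta_1,\dots,\zeta_d\in\C\setminus\R$ put
\[
\Psi=\prod_{j=2}^ds(\zeta_j),\qquad \Psi_i=\prod_{2\le j\le d,\ j\ne i}s(\zeta_j).
\]
Assume that for each $d\ge1$, uniformly for the $\zeta_i$ in compact subsets of $\C\setminus\R$,
\begin{multline}\label{loop}
\E\Big[\Big(\frac{2-\beta}\beta s'(\zeta_1)+s(\zeta_1)^2+1\Big)\Psi
+\frac2\beta\sum_{i=2}^d\Psi_i\,\partial_{\zeta_i}\frac{s(\zeta_1)-s(\zeta_i)}{\zeta_1-\zeta_i}\Big]\\
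=o(1)\Big(1+\E\max_i|s(\zeta_i)|^{d+1}\Big).
\end{multline}
Then $\sum_\mu\delta_{x^N_\mu}$ converges in distribution, for the vague topology, to the $\mathrm{Sine}_\beta$ process of intensity $1/\pi$.
\end{lemma}

Let $M_t=\sum_\alpha\int_0^tM_\alpha\,db_\alpha$ be an It\^o integral with values in $d_1\times d_2$ matrices. Its \emph{rate} is
\[
\max\Big\{\Big\|\sum_\alpha M_\alpha^*M_\alpha\Big\|,\ \Big\|\sum_\alpha M_\alpha M_\alpha^*\Big\|\Big\}.
\]
The next lemma is the continuous form of the matrix Freedman inequality \cite{Tropp}.

\begin{lemma}\label{l:mart}
If the integral of the rate over $[0,1]$ is almost surely at most $\sigma^2$, then
\[
\mathrm P\Big(\sup_{t\le1}\|M_t\|\ge x\Big)\le(d_1+d_2)e^{-x^2/(2\sigma^2)} .
\]
\end{lemma}

\begin{proof}
After Hermitian dilation we may take $M$ Hermitian of size $d_1+d_2$. Let $v_t$ be the integrated rate. For Hermitian $X,Y$ and $0\le u\le1$ we have $\Tr(e^{uX}Ye^{(1-u)X}Y)\le\Tr(e^XY^2)$. By It\^o's formula, $e^{-c^2v_t/2}\Tr e^{cM_t}$ is therefore a positive supermartingale. Apply the maximal inequality with $c=x/\sigma^2$.
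\end{proof}

\subsection{Reduction of Theorem~\ref{t:1} to \eqref{tail} and \eqref{near}}

Let $G(z)=(H-z)^{-1}$ and $m(z)=\int_{-2}^2\varrho(x)(x-z)^{-1}dx$, so that $m=-1/(z+m)$ and $|m|\le1$. Put
\[
\delta=\frac\varepsilon{20},\qquad \eta_*=N^{-1+16\delta},\qquad z_*=E+\ii\eta_*,\qquad
\varpi(x)=\frac{\eta_*}{|x-E|+\eta_*},
\]
and let $\|Y\|_\varpi=\|\varpi(H)^{1/2}Y\varpi(H)^{1/2}\|_2$.

\begin{proposition}\label{p:key}
Assume (A1)--(A3), and let $\mathcal I\subset(-2,2)$ be a compact interval. For each $E\in\mathcal I$, with overwhelming probability,
\begin{align}
&\max_e\big\|\cP_e[G(z_*)]-m(z_*)\big\|\le N^{-12\delta},\label{tail}\\
&\max_e\sum_{Q\in\cQ_e}\|Q\|_\varpi^2\le N^{-4\delta}.\label{near}
\end{align}
The bound on the probability is uniform in $E\in\mathcal I$.
\end{proposition}

\begin{lemma}\label{l:red}
Assume (A2), and assume that \eqref{tail} and \eqref{near} hold with overwhelming probability. Then $\xi_E^N$ converges to $\mathrm{Sine}_\beta$.
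\end{lemma}

\begin{proof}
Put $\varkappa=\pi\varrho(E)$, $g=\tr G$, and
\[
s(\zeta)=\frac1\varkappa\Big\{g\Big(E+\frac\zeta{N\varkappa}\Big)+\frac E2\Big\}.
\]
This function has the form required in Lemma~\ref{l:BH}, and its poles are the points of $\xi^N_E$. The constant $E/2$ absorbs the confining force, because
\begin{equation}\label{square}
1+Eg+g^2=\varkappa^2(s^2+1).
\end{equation}

Let the $\zeta_i$ lie in a compact subset of $\C\setminus\R$. Write $z_i=E+\zeta_i/(N\varkappa)$ and $G=G(z_1)$. Gaussian integration by parts in $1+z_1g(z_1)=\tr(HG)$ gives
\[
\E\Big[\big\{1+z_1g(z_1)+\tr\big((S+S')[G]G\big)\big\}\Psi
+\frac2{\beta\varkappa}\sum_{i=2}^d\Psi_i\sum_\alpha\tr(A_\alpha G)\tr\big(A_\alpha G(z_i)^2\big)\Big]=0 .
\]
For $\beta=1$ we used that $\tr(A_\alpha G)=0$ when $\theta_\alpha=0$, since $G$ is symmetric. We insert \eqref{split}, \eqref{cov}, \eqref{Sprime}, \eqref{square}, and
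\[
\tr\big(G\,G(z_i)^2\big)=\partial_{z_i}\frac{g(z_1)-g(z_i)}{z_1-z_i}.
\]
It follows that $\varkappa^2$ times the left-hand side of \eqref{loop} equals
\[
-\E\Big[\{(z_1-E)g(z_1)+\mathsf e_1+\mathsf e_2\}\Psi+\frac2{\beta\varkappa}\sum_{i=2}^d\mathsf e_{3,i}\Psi_i\Big].
\]
Here $\mathsf e_1=\tr(S^\circ[G]G)$ and
\[
\mathsf e_2=\frac{1_{\beta=1}}{N^2}\sum_e\sum_{Q\in\cQ_e}\Tr(Q^\sharp GQ^\tp G),\qquad
\mathsf e_{3,i}=\frac1{N^3}\sum_e\sum_{Q\in\cQ_e}\Tr\big(GQ\,G(z_i)^2Q^\sharp\big).
\]
All these quantities, and $\Psi$ and $\Psi_i$, are bounded by a deterministic power of $N$. It therefore suffices to estimate the errors on the event where \eqref{tail} and \eqref{near} hold.

Since $\eta_*\ge1/N$, we have $|x-z_i|^{-1}\le CN\varpi(x)\le CN$ for real $x$. The map $Q\mapsto Q^\sharp$ extends to an operator of norm at most $\|V_e\|^2$ on the span of $\cQ_e$. Hence
\[
\sum_Q\|Q^\sharp\|_\varpi^2\le\|V_e\|^4\sum_Q\|Q\|_\varpi^2 .
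\]
For $\beta=1$ we also have $\|Q^\tp\|_\varpi=\|Q\|_\varpi$. The Cauchy--Schwarz inequality, (A2) and \eqref{near} give $|\mathsf e_2|+|\mathsf e_{3,i}|\le CN^{-4\delta}$.

By \eqref{split}, $|\mathsf e_1|\le C_0\max_e\sum_{Q\in\cQ_e}|\tr(QG)|^2$. We split $G$ into the tail $G(z_*)$ and the near part $G-G(z_*)$. By \eqref{tail},
\[
\sum_{Q\in\cQ_e}|\tr(QG(z_*))|^2\le N^{-24\delta}.
\]
For the near part, note that $|(x-z_1)^{-1}-(x-z_*)^{-1}|\le C\varpi(x)/|x-z_1|$. Expanding in eigenvectors, we obtain
\[
\big|\tr\big(Q\{G-G(z_*)\}\big)\big|^2\le\frac C{N^2}\sum_\mu\frac1{|\lambda_\mu-z_1|^2}\,\|Q\|_\varpi^2
\le C|s(\zeta_1)|\,\|Q\|_\varpi^2 .
\]
Thus $|\mathsf e_1|\le CN^{-4\delta}(1+|s(\zeta_1)|)$. Finally, $|(z_1-E)g(z_1)|\le CN^{-1}(1+|s(\zeta_1)|)$. This proves \eqref{loop}, and Lemma~\ref{l:BH} applies.
\end{proof}

\section{Subsidiary estimates}\label{s:3}

In this section and the next we assume (A1)--(A3) and take $E\in\mathcal I$. We fix an even integer $k\ge2/\delta$. The constants $c,C>0$ depend only on $\varepsilon,\gamma,C_0,\mathcal I$ and $k$. We write $x\lesssim y$ if $x\le C(\log N)^Cy$.

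\subsection{Resolvents along characteristics}

Replace the $b_\alpha$ by independent Brownian motions started at $0$. This gives a process $H_t$ with $H_0=0$ and $H_1=H$ in law. Let $\{z_j\}$ be the $O(\log N)$ points $E\pm\ii2^h\eta_*$ with integer $h\ge0$ and $2^h\eta_*<2$. Put $m_j=m(z_j)$, so that $|\im m_j|\ge c$. For $0\le t\le1$ let
\[
z_j(t)=z_j+(1-t)m_j,\qquad G_j=(H_t-z_j(t))^{-1},\qquad \eta=\eta_t=\eta_*+1-t .
\]
Then $G_j=m_jI$ at $t=0$, and $|\im z_j(t)|\ge c\eta$. By It\^o's formula,
\begin{equation}\label{dG}
dG_j=-G_j\,dH_t\,G_j+G_j\Theta_jG_j\,dt,\qquad \Theta_j=S[G_j]-m_j+S'[G_j].
\end{equation}

With $\epsilon_j=\operatorname{sgn}(\im z_j)/(2\ii)$ we define
\[
\Lambda=I+\sum_j\epsilon_jG_j=I+\sum_{j:\,\im z_j>0}\im G_j,\qquad p=\eta\Lambda,\qquad r=p^{1/2},\qquad \wt Y=rYr .
\]
The positive matrix $p$ serves as a smooth spectral projection onto a window of width $\eta$ around $E$.

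\begin{lemma}\label{l:weight}
We have $\|p\|\lesssim1$ and $\Lambda\ge c(|H_t-E|+\eta)^{-1}$. Moreover,
\begin{equation}\label{factor}
G_j=\eta^{-1}ru_jr,\qquad\|u_j\|\le C,
\end{equation}
where $u_j=G_j\Lambda^{-1}$ is a function of $H_t$.
\end{lemma}

\begin{proof}
Put $y_j=|\im z_j|+1-t$. Then $|\im z_j(t)|\ge cy_j$ and $|z_j(t)-E|\le y_j$. So $|x-z_j(t)|$ is comparable to $|x-E|+y_j$ for real $x$. With $y=|x-E|+\eta$, this gives $|x-z_j(t)|^{-1}\le C/y$, and in particular $\|p\|\lesssim1$.

The smallest $y_j$ is $\eta$, the largest is at least $1$, and consecutive values have ratio at most $2$. If $y\le1$, some $z_j$ in the upper half-plane thus has $y\le y_j\le2y$. For this $j$ we get $\im(x-z_j(t))^{-1}\ge c/y$. If $y>1$, the term $I$ in $\Lambda$ gives the same lower bound. The remaining claims follow.
\end{proof}

For each pair $i,j$ let $\cT[Y]=G_iYG_j$. Let $\Pi$ be the identity map of $M_N$ if $z_i$ and $z_j$ lie in the same half-plane. Otherwise let $\Pi$ be the projection onto traceless matrices. In both cases $\Pi$ commutes with $S$ and with every $\cP_e$. Put
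\[
\cT^0=m_im_j(1-tm_im_jS)^{-1}\Pi .
\]
Then $\|\cT^0\|_{2\to2}\le C$. On traceless matrices this follows from (A3). The identity matrix matters only for equal half-planes, where
\[
|1-tm_im_j|\ge|m_i|\,|\im(m_i^{-1}-tm_j)|\ge c .
\]
Suppressing $i,j$ from the notation, we set for $e,f\in\cE$
\[
T_{ef}=\Pi\cP_e\,\cT\,\cP_f\Pi,\qquad T^0_{ef}=\Pi\cP_e\,\cT^0\,\cP_f\Pi .
\]

\subsection{Four control inequalities}

Define
\[
R=N^{2\delta}(1+N^{1-40\delta}\eta),\qquad W=N^{2-37\delta}\eta^2+N^{1-21\delta}\eta .
\]
Assumption (A1) reads $n_e^2\le N^{1-40\delta}$. The small parameter of the argument is
\begin{equation}\label{small}
\frac R{N\eta}\le2N^{-14\delta}.
\end{equation}
We consider the following inequalities, for all $e,f,i,j$:
\begin{align}
\|\cP_e[G_j]-m_j\|&\le N^{-12\delta},\label{C1}\\
\|T_{ef}-T^0_{ef}\|_{2\to2}&\le N^{-11\delta}/\eta,\label{C2}\\
\Tr\big[(n_e\Tr_{e^c}p)^k\big]&\le R^k,\label{C3}\\
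\sum_{Q\in\cQ_e}\|\wt Q\|_2^2&\le W.\label{C4}
\end{align}
The left-hand sides of \eqref{C1} and \eqref{C2} vanish at $t=0$. Since $\|p\|\lesssim1$, those of \eqref{C3} and \eqref{C4} are always $\lesssim Nn_e^{2k}$ and $\lesssim Nn_e^2$, respectively. Hence
\begin{equation}\label{early}
\Tr\big[(n_e\Tr_{e^c}p)^k\big]\lesssim N^{-\delta}R^k,\qquad
\sum_{Q\in\cQ_e}\|\wt Q\|_2^2\lesssim N^{-\delta}W\qquad\text{if }\eta\ge N^{-\delta}.
\end{equation}
Let $\tau$ be the first time at which equality occurs in one of \eqref{C1}--\eqref{C4}, with $\tau=1$ if there is no such time. For large $N$, all four inequalities hold on $[0,\tau]$ by continuity.

\begin{lemma}\label{l:cons}
The following estimates hold on $[0,\tau]$, for all $K\in\cA_e$ and $Y\in M_N$:
\begin{align}
&\|\cP_e[p]\|\lesssim\eta,\qquad\|\wt K\|_2^2\lesssim\eta\|K\|_2^2,\label{a}\\
&n_e\|\Tr_{e^c}p\|\le R,\qquad\Big\|\sum_{Q\in\cQ_e^+}\wt Q^2\Big\|\lesssim R,\label{b}\\
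&\sum_\alpha|\Tr(A_\alpha\wt Y)|^2\lesssim\frac RN\|Y\|_2^2,\label{c}\\
&\|rS'[\wt Y]r\|_s\lesssim\frac RN\|Y\|_s\quad(s=2,\infty),\qquad\|\wt\Theta_j\|\lesssim N^{-12\delta},\label{d}\\
&\sum_{Q\in\cQ_e}|\tr(QG_iG_j)|^2\lesssim N^{-22\delta}\eta^{-2}.\label{e}
\end{align}
\end{lemma}

\begin{proof}
The first bound in \eqref{a} follows from \eqref{C1}. The second follows from
\[
\|\wt K\|_2^2\le\|p\|\Tr(pKK^*)=\|p\|\Tr(\cP_e[p]KK^*).
\]
The bounds \eqref{b} follow from \eqref{C3} and \eqref{twirl}.

For $Z\in M_{D_e}$ we have
\[
\|r(a_e\otimes Z)r\|_2^2\le\|p\|\Tr\big(p\,(a_e^2\otimes ZZ^*)\big)
\le\|p\|\,\|V_e\|^2\,\|\Tr_{e^c}p\|\,\|Z\|_2^2 .
\]
So the functional $Z\mapsto D_e^{-1/2}\Tr((a_e\otimes Z)\wt Y)$ has squared norm $\lesssim\|V_e\|^2(R/N)\|Y\|_2^2$. Summing over $e$ gives \eqref{c}.

For Hermitian families $B_Q,B'_Q$ and $s=2,\infty$, the Cauchy--Schwarz inequality gives
\[
\Big\|\sum_QB_QY^\tp B_Q'\Big\|_s\le\Big\|\sum_QB_Q^2\Big\|^{1/2}\Big\|\sum_QB_Q'^2\Big\|^{1/2}\|Y\|_s .
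\]
Let $\beta=1$, so that $r$ is real symmetric. In the last expression of \eqref{Sprime} we take $B_Q=rV_eQV_er$ and $B'_Q=rQ^\tp r$. We have $\Tr_{e^c}(V_epV_e)\le\|V_e\|^2\Tr_{e^c}p$. By \eqref{twirl} and \eqref{b}, the two sums of squares have norms $\lesssim\|V_e\|^4R$ and $\lesssim R$. This proves the first bound in \eqref{d}. With \eqref{factor} and \eqref{small} it gives
\begin{equation}\label{SpG}
\|rS'[G_j]r\|\lesssim N^{-14\delta}.
\end{equation}
By (A2) we also have
\begin{equation}\label{SG}
S[G_j]-m_j=\sum_f\cL_f\big[\cP_f[G_j]-m_j\big].
\end{equation}
The second bound in \eqref{d} now follows from \eqref{C1}.

The left-hand side of \eqref{e} equals $N^{-1}\|\cP_e^\circ[G_iG_j]\|_2^2$. For opposite half-planes we use $G_iG_j=(G_i-G_j)/(z_i(t)-z_j(t))$ and \eqref{C1}. For equal half-planes we use $\cP_e[G_iG_j]=T_{ee}[I]$ and \eqref{C2}, noting that $T^0_{ee}[I]$ is a scalar matrix.
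\end{proof}

\begin{lemma}\label{l:interp}
Let $\Phi[Y]=rS^\circ[\wt Y]r$, and let $\mathrm{id}$ be the identity map of a matrix algebra of any size. On $[0,\tau]$, for $k/(k-1)\le s\le k$,
\[
\|\Phi\otimes\mathrm{id}\|_{s\to s}\lesssim\eta\,(\eta+N^{-11\delta})^{2/k}.
\]
\end{lemma}

\begin{proof}
By \eqref{split}, $\Phi$ is the difference of the completely positive maps $Y\mapsto rS[\wt Y]r$ and $Y\mapsto p\tr\wt Y$. By \eqref{a}, each sends $I$ to a matrix of norm $\lesssim\eta$. Hence $\|\Phi\otimes\mathrm{id}\|_{\infty\to\infty}\lesssim\eta$. As $\Phi$ is self-adjoint, the same bound holds for $s=1$.

Let $K\in\cA_e$ be traceless, and expand both factors $\Lambda$ in $\|\wt K\|_2^2=\eta^2\Tr(\Lambda K\Lambda K^*)$. The terms with two resolvents are bounded by \eqref{C2}, and those with one resolvent by \eqref{C1}. This gives
\[
\|\wt K\|_2^2\lesssim\eta(\eta+N^{-11\delta})\|K\|_2^2 .
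\]
Now $\Phi=\sum_e\mathcal C_e\cL_e\mathcal C_e^*$ with $\mathcal C_e[Y]=r\cP_e^\circ[Y]r$. Therefore
\[
\|\Phi\otimes\mathrm{id}\|_{2\to2}=\|\Phi\|_{2\to2}\lesssim\eta(\eta+N^{-11\delta}).
\]
Interpolation completes the proof.
\end{proof}

\begin{lemma}\label{l:dyadic}
Let $\phi>0$ be deterministic and nondecreasing on $[0,1]$, with $\phi(t')\le C\phi(t)$ whenever $\eta_{t'}\ge\eta_t/2$. Let $M$ be a matrix It\^o integral of dimensions at most $N^2$, whose rate is $\lesssim\phi^2/\eta$ on $[0,\tau]$. Then, with overwhelming probability, $\|M_t\|\lesssim\phi(t)$ for all $t\le\tau$.
\end{lemma}

\begin{proof}
The rate of $M_{\cdot\wedge\tau}$, integrated up to time $t$, is $\lesssim\phi(t)^2$. Apply Lemma~\ref{l:mart} with $x=\sigma\log N$ up to each of the $O(\log N)$ times at which $\eta_t/\eta_*$ is a power of two.
\end{proof}

We shall apply this lemma to polynomially many martingales, so its conclusions hold simultaneously.

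\section{Proof of \eqref{tail} and \eqref{near}}\label{s:4}

We improve each of \eqref{C1}--\eqref{C4} by a power of $N$ on $[0,\tau]$.

\begin{lemma}\label{l:41}
With overwhelming probability, $\|\cP_e[G_j]-m_j\|\lesssim N^{-13\delta}$ on $[0,\tau]$ for all $e$ and $j$.
\end{lemma}

\begin{proof}
Apply $\cP_e$ to \eqref{dG}. We first estimate the martingale part, regarding $\cP_e[\cdot]$ as an $n_e\times n_e$ matrix. Let $x\in\C^{n_e}$ be a unit vector, and let $y$ run over an orthonormal basis. By \eqref{factor},
\[
\big\langle y,\cP_e[G_jA_\alpha G_j]x\big\rangle
=\frac1{D_e\eta^2}\Tr\big(A_\alpha\,ru_j\,r(xy^*\otimes I)r\,u_jr\big).
\]
By \eqref{a} and \eqref{b},
\[
\sum_y\|r(xy^*\otimes I)r\|_2^2=\Tr\big(p\,(xx^*\otimes\Tr_{e^c}p)\big)\lesssim\frac R{n_e}D_e\eta .
\]
Hence \eqref{c} and \eqref{small} yield
\[
\sum_\alpha\big|\cP_e[G_jA_\alpha G_j]x\big|^2\lesssim\frac{R^2}{N^2\eta^3}\lesssim\frac{N^{-28\delta}}\eta .
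\]
The adjoint has the same form, with $G_j^*$ in place of $G_j$. By Lemma~\ref{l:dyadic}, the martingale part has operator norm $\lesssim N^{-14\delta}$.

We next consider the drift. By \eqref{factor}, \eqref{SpG} and \eqref{a},
\[
\big\|\cP_e\big[G_jS'[G_j]G_j\big]\big\|\lesssim\eta^{-2}N^{-14\delta}\|\cP_e[p]\|\lesssim N^{-14\delta}/\eta .
\]
By \eqref{SG}, the rest of the drift is $\sum_fT_{ef}\cL_f[\cP_f[G_j]-m_j]$, where $T_{ef}$ belongs to the pair $(j,j)$. For this pair we have two bounds without logarithmic factors:
\[
\|T_{ef}\|_{2\to2}\le\frac{C(\eta+N^{-11\delta})}\eta,\qquad
\|T_{ef}\|_{\infty\to\infty}\le\|\cP_e[G_jG_j^*]\|\le\frac C\eta .
\]
The first follows from \eqref{C2}. The second uses the Cauchy--Schwarz inequality, the identity $G_jG_j^*=G_j^*G_j=\im G_j/\im z_j(t)$, and \eqref{C1}. By interpolation,
\[
\|T_{ef}\|_{k\to k}\le C\eta^{-1}(\eta+N^{-11\delta})^{2/k}.
\]
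The integral of the right-hand side over $[0,1]$ is at most a constant. Gronwall's inequality, applied to $\max_e\|\cP_e[G_j]-m_j\|_k$, shows that this maximum is $\lesssim N^{1/k}N^{-14\delta}$. The claim follows because $\|\cdot\|\le\|\cdot\|_k$ and $1/k\le\delta$.
\end{proof}

\begin{lemma}\label{l:42}
With overwhelming probability, $\|T_{ef}-T^0_{ef}\|_{2\to2}\lesssim N^{-12\delta}/\eta$ on $[0,\tau]$ for all $e,f,i,j$.
\end{lemma}

\begin{proof}
By \eqref{dG}, for deterministic $K'$,
\begin{align*}
d\cT[K']={}&-G_i\,dH_t\,G_iK'G_j-G_iK'G_j\,dH_t\,G_j\\
&+\big\{\cT S\cT[K']+G_i\Theta_iG_iK'G_j+G_iK'G_j\Theta_jG_j\big\}dt .
\end{align*}
We test this with $K\in\Pi\cA_e$ and $K'\in\Pi\cA_f$ such that $\|K\|_2=\|K'\|_2=1$. By \eqref{factor}, \eqref{a} and \eqref{d},
\[
|\Tr(KG_i\Theta_iG_iK'G_j)|=\eta^{-3}|\Tr(\wt Ku_i\wt\Theta_iu_i\wt{K'}u_j)|\lesssim N^{-12\delta}\eta^{-2}.
\]
The term containing $\Theta_j$ obeys the same bound.

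For equal half-planes, $S=\Pi S\Pi$. For opposite half-planes, $S-\Pi S\Pi$ is the map $Y\mapsto(\tr Y)I$. Its contribution is $N^{-1}\Tr(KG_iG_j)\Tr(K'G_iG_j)$, whose modulus is $\lesssim N^{-22\delta}\eta^{-2}$ by \eqref{e}. In both cases, therefore,
\begin{equation}\label{riccati}
dT_{ef}=\sum_{f'}T_{ef'}\cL_{f'}T_{f'f}\,dt+\mathcal R_{ef}\,dt+dM_{ef},\qquad
\|\mathcal R_{ef}\|_{2\to2}\lesssim N^{-12\delta}\eta^{-2},
\end{equation}
where $M_{ef}$ is a martingale. The maps $T^0_{ef}$ solve the same equation with $\mathcal R=M=0$, and they have the same initial values.

To bound the rate of $M_{ef}$, we expand in the orthonormal basis $\{N^{-1/2}Q\}_{Q\in\cQ_e^+}$ of $\cA_e$. By \eqref{c}, \eqref{b} and \eqref{a}, in this order,
\begin{align*}
\frac1N\sum_{Q\in\cQ_e^+}\sum_\alpha|\Tr(A_\alpha G_iK'G_jQG_i)|^2
&\lesssim\frac R{N^2\eta^6}\sum_{Q\in\cQ_e^+}\|\wt{K'}u_j\wt Q\|_2^2\\
&\lesssim\frac{R^2}{N^2\eta^6}\|\wt{K'}\|_2^2\lesssim\frac{N^{-28\delta}}{\eta^3}.
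\end{align*}
The second noise term is treated in the same way. For the adjoint we exchange the roles of $K$ and $K'$. Lemma~\ref{l:dyadic} gives $\|M_{ef}\|_{2\to2}\lesssim N^{-14\delta}/\eta$.

Let $\Delta=\max_{e,f}\|T_{ef}-T_{ef}^0\|_{2\to2}$. By (A2), the quadratic terms in the equations for $T$ and $T^0$ differ by at most $C\Delta+C\Delta^2$. Moreover, $\Delta^2\le N^{-22\delta}\eta^{-2}$ by \eqref{C2}. Integrating \eqref{riccati}, we obtain
\[
\Delta(t)\le C\int_0^t\Delta(t')\,dt'+C(\log N)^CN^{-12\delta}/\eta_t .
\]
Since $1/\eta_t$ is increasing, Gronwall's inequality gives the claim.
\end{proof}

\begin{lemma}\label{l:43}
With overwhelming probability, on $[0,\tau]$ and for all $e$,
\[
\Tr\big[(n_e\Tr_{e^c}p)^k\big]\lesssim N^{-2\delta/k}R^k,\qquad
\sum_{Q\in\cQ_e}\|\wt Q\|_2^2\lesssim N^{-2\delta/k}W .
\]
\end{lemma}

\begin{proof}
We treat the two quantities together. Let $\bK$ be a deterministic Hermitian matrix on $\C^N\otimes\C^{n'}$. We identify $Y\in M_N$ with $Y\otimes I$, and write $\Tr_1$ and $\Tr_2$ for the partial traces over $\C^N$ and $\C^{n'}$. Put $\bB=r\bK r$ and $F=\Tr\bB^l$. We use two choices of $\bK$ and $l$.

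\smallskip
(a) Let $l=k$, $n'=n_e$ and $\bK=n_e\Omega\Omega^*$. Here $\Omega:\C^{D_e}\to\C^N\otimes\C^{n_e}$ is given by $\Omega u=\sum_x(x\otimes u)\otimes x$, with $x$ running over the standard basis of $\C^{n_e}$. Then $\Omega^*p\Omega=\Tr_{e^c}p$. So $\bB$ is positive semidefinite of rank at most $N$, and $F$ is the left-hand side of \eqref{C3}. Also $\Tr_1\bB=n_e(\Tr_ep)^\tp$, whence by \eqref{a}
\begin{equation}\label{Tr1}
\|\Tr_1\bB\|=N\|\cP_e[p]\|\lesssim N\eta .
\end{equation}
In this case put $F_*=R^k$.

(b) Let $l=2$ and $\bK=\bigoplus_{Q\in\cQ_e}Q$. Then $F$ is the left-hand side of \eqref{C4}. In this case put $F_*=W$.

\smallskip
In both cases $F\le F_*$ on $[0,\tau]$, and $\phi=\eta^{-l}F_*$ satisfies the assumptions of Lemma~\ref{l:dyadic}. Let $t_0$ be the time at which $\eta=N^{-\delta}$. For $t\le t_0$ the claim follows from \eqref{early}, so let $t_0\le t\le\tau$.

By \eqref{dG} and \eqref{factor},
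\[
\eta\,d\Lambda=r\Big(\sum_\alpha\sqrt{\theta_\alpha}\,\Xi_\alpha\,db_\alpha+\Xi_0\,dt\Big)r,
\]
with the Hermitian matrices
\[
\Xi_\alpha=-\frac1\eta\sum_j\epsilon_ju_j\wt A_\alpha u_j,\qquad
\Xi_0=\frac1\eta\sum_j\epsilon_ju_j\wt\Theta_ju_j .
\]
Since $\eta^{-l}F=\Tr[(\Lambda\bK)^l]$, It\^o's formula gives
\begin{equation}\label{dF}
\eta^l\,d(\eta^{-l}F)=l\sum_\alpha\sqrt{\theta_\alpha}\Tr(\Xi_\alpha\bB^l)\,db_\alpha
+\Big\{l\Tr(\Xi_0\bB^l)+\frac l2\sum_{h=1}^{l-1}\Gamma_h\Big\}dt,
\end{equation}
where $\Gamma_h=\sum_\alpha\theta_\alpha\Tr(\Xi_\alpha\bB^h\Xi_\alpha\bB^{l-h})$. As $l$ is even, $\|\Tr_2\bB^l\|_2\le F$. Hence \eqref{c}, \eqref{d} and \eqref{small} give
\begin{equation}\label{first}
\sum_\alpha|\Tr(\Xi_\alpha\bB^l)|^2\lesssim\frac{N^{-14\delta}F_*^2}\eta,\qquad
|\Tr(\Xi_0\bB^l)|\lesssim\frac{N^{-12\delta}F_*}\eta .
\end{equation}

We claim that
\begin{equation}\label{Gamma}
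|\Gamma_h|\lesssim N^{-2\delta/k}F_*/\eta .
\end{equation}
Let $\Gamma_h^*$ be defined as $\Gamma_h$, but with every $\theta_\alpha$ replaced by $1$. In case (a) each summand is nonnegative, so $0\le\Gamma_h\le2\Gamma_h^*$. In case (b) the difference $\Gamma_1-\Gamma_1^*$ is the contribution of $S'$. By \eqref{d} with $s=2$, its modulus is $\lesssim RF/(N\eta^2)\lesssim N^{-14\delta}F_*/\eta$. It is thus enough to prove \eqref{Gamma} for $\Gamma_h^*$.

Put $v_{ij}=pu_iu_j$. Summing over $\alpha$ and using \eqref{split}, we find
\begin{equation}\label{two}
\Gamma^*_h=\frac1{\eta^2}\sum_{i,j}\epsilon_i\epsilon_j
\Big\{\Tr\big((\Phi\otimes\mathrm{id})[u_i\bB^hu_j]\,u_j\bB^{l-h}u_i\big)+\frac{\mathsf t_{ij}}N\Big\},
\end{equation}
where
\[
\mathsf t_{ij}=\Tr\big(\Tr_1(v_{ij}\bB^h)\Tr_1(v_{ij}\bB^{l-h})\big).
\]
To the first term in \eqref{two} we apply H\"older's inequality and Lemma~\ref{l:interp} with $s=l/h$. We have $\|\bB^h\|_{l/h}\|\bB^{l-h}\|_{l/(l-h)}=F$ and $\eta\le N^{-\delta}$. So this term contributes $\lesssim N^{-2\delta/k}F_*/\eta$.

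We estimate $\mathsf t_{ij}$ in case (a). Write $\bB=\sum_\mu\sigma_\mu\pi_\mu$ with $\sigma_\mu>0$ and mutually orthogonal rank-one projections $\pi_\mu$. Put $\omega_\mu=\sigma_\mu\Tr_1\pi_\mu\ge0$. Then $\Tr\omega_\mu=\sigma_\mu$ and $\sum_\mu\omega_\mu=\Tr_1\bB$. The matrix $v_{ij}$ is a combination, with coefficients $\pm1,\pm\ii$, of four positive semidefinite matrices $v\in M_N$ with $\|v\|\lesssim1$. For each of them, $0\le\Tr_1(v\pi_\mu)\le\|v\|\Tr_1\pi_\mu$. Using $\sigma_\mu^{h-1}\sigma_\nu^{k-h-1}\le\sigma_\mu^{k-2}+\sigma_\nu^{k-2}$, we get
\[
|\mathsf t_{ij}|\lesssim\sum_{\mu,\nu}\sigma_\mu^{h-1}\sigma_\nu^{k-h-1}\Tr(\omega_\mu\omega_\nu)
\le2\|\Tr_1\bB\|\Tr\bB^{k-1}\lesssim N\eta\,N^{1/k}R^{k-1}.
\]
The last step uses \eqref{Tr1}, H\"older's inequality and the bound on the rank. Since $R\ge N^{2\delta}$, we obtain $|\mathsf t_{ij}|/(N\eta^2)\lesssim N^{-\delta}F_*/\eta$.

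In case (b) we have $\Tr(v_{ij}\wt Q)=N\eta^2\tr(QG_iG_j)$. By \eqref{e},
\[
\frac{|\mathsf t_{ij}|}{N\eta^2}\le N\eta^2\sum_{Q\in\cQ_e}|\tr(QG_iG_j)|^2\lesssim N^{1-22\delta}\le\frac{N^{-\delta}W}\eta .
\]
This proves \eqref{Gamma}.

Finally, we divide \eqref{dF} by $\eta^l$ and integrate from $t_0$ to $t$. Recall that $\phi$ is nondecreasing. The initial value is $\lesssim N^{-\delta}\phi(t)$ by \eqref{early}. The martingale is $\lesssim N^{-7\delta}\phi(t)$ by \eqref{first} and Lemma~\ref{l:dyadic}. The drift contributes $\lesssim N^{-2\delta/k}\phi(t)$ by \eqref{first} and \eqref{Gamma}. Hence $F\lesssim N^{-2\delta/k}F_*$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:key}]
By Lemmas~\ref{l:41}--\ref{l:43}, with overwhelming probability all of \eqref{C1}--\eqref{C4} are strict at time $\tau$. On this event $\tau=1$. At $t=1$ we have $\eta=\eta_*$, and $G(z_*)$ is one of the $G_j$. So \eqref{C1} gives \eqref{tail}. Moreover, $W=2N^{-5\delta}$ at $t=1$, and $p$ is a function of $H$ with $p\ge c\varpi(H)$ by Lemma~\ref{l:weight}. So \eqref{C4} gives \eqref{near} for large $N$. All constants were uniform in $E\in\mathcal I$.
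\end{proof}

\section{Proof of Theorem~\ref{t:1}}\label{s:5}

By Proposition~\ref{p:key} and Lemma~\ref{l:red}, $\xi^N_E$ converges to $\mathrm{Sine}_\beta$ for every matrix \eqref{Hgen} that satisfies (A1)--(A3). It remains to check these assumptions for \eqref{H}.

We have $|\cE|\le2^L\le N$, and we take $a_e=\sqrt{w_e}\,I$. Then (A1) is \eqref{size}, (A2) holds with $C_0=1$, and $S=\sum_ew_e\cP_e$. For a nonempty set $\mathsf s$ of sites, consider the matrices $\bigotimes_vY_v$ with $Y_v$ traceless for $v\in\mathsf s$ and $Y_v=I$ otherwise. Their linear spans, as $\mathsf s$ varies, form an orthogonal decomposition of the traceless matrices. On the span belonging to $\mathsf s$, the projection $\cP_e$ is the identity if $e\cap\mathsf s=\emptyset$, and it vanishes otherwise. So $S$ acts there as the scalar $\sum_{e:\,e\cap\mathsf s=\emptyset}w_e$, which lies in $[0,1-\gamma]$ by \eqref{cover}. This is (A3). \qed

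\section{Proof of Theorem~\ref{t:2}}\label{s:6}

We use only (A1)--(A3). Choose at most $N$ points of $\mathcal I$ such that every point of $\mathcal I$ is within $\eta_*$ of one of them. With overwhelming probability, \eqref{near} holds at all chosen points.

Let $H\psi=\lambda\psi$ with $|\psi|=1$ and $\lambda\in\mathcal I$, and let $E$ be a chosen point within $\eta_*$ of $\lambda$. Then $\varpi(\lambda)\ge1/2$, so $|\langle\psi,Q\psi\rangle|\le2\|Q\|_\varpi$. Parseval's identity in $\cA_e$ gives
\[
n_e\Tr\big[(\rho_\psi^e)^2\big]-1=n_e\Big\|\rho^e_\psi-\frac I{n_e}\Big\|_2^2
=\sum_{Q\in\cQ_e}|\langle\psi,Q\psi\rangle|^2\le4N^{-4\delta}.
\]
Since $4\delta=\varepsilon/5$, this proves \eqref{purity} for large $N$. The bound in trace norm follows from $\|\cdot\|_1\le\sqrt{n_e}\,\|\cdot\|_2$. The bound on the entropy follows from $-\Tr(\rho\log\rho)\ge-\log\Tr\rho^2$. \qed

\begin{thebibliography}{99}

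\bibitem{AEKN} Alt, J., Erd\H{o}s, L., Kr\"uger, T., Nemish, Y., Location of the spectrum of Kronecker random matrices, Ann. Inst. Henri Poincar\'e Probab. Stat. \textbf{55} (2019).

\bibitem{BBH} Bandeira, A. S., Boedihardjo, M. T., van Handel, R., Matrix concentration inequalities and free probability, Invent. Math. \textbf{234} (2023).

\bibitem{BF} Bohigas, O., Flores, J., Two-body random Hamiltonian and level density, Phys. Lett. B \textbf{34} (1971).

\bibitem{BH} Bourgade, P., Huang, J., Loop equations characterize random matrix statistics, arXiv:2607.07617.

\bibitem{CC} Charlesworth, I., Collins, B., Matrix models for $\varepsilon$-free independence, Arch. Math. \textbf{116} (2021).

\bibitem{CGV} Chen, C.-F., Garza-Vargas, J., van Handel, R., A new approach to strong convergence II. The classical ensembles, arXiv:2412.00593.

\bibitem{CEH} Cipolloni, G., Erd\H{o}s, L., Henheik, J., Eigenstate thermalisation at the edge for Wigner matrices, arXiv:2309.05488.

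\bibitem{CES} Cipolloni, G., Erd\H{o}s, L., Schr\"oder, D., Optimal multi-resolvent local laws for Wigner matrices, Electron. J. Probab. \textbf{27} (2022).

\bibitem{CY} Collins, B., Yuan, W., Strong convergence for tensor GUE random matrices, preprint (2024).

\bibitem{EKN} Erd\H{o}s, L., Kr\"uger, T., Nemish, Y., Local laws for polynomials of Wigner matrices, J. Funct. Anal. \textbf{278} (2020), arXiv:1804.11340.

\bibitem{EKS} Erd\H{o}s, L., Kr\"uger, T., Schr\"oder, D., Random matrices with slow correlation decay, Forum Math. Sigma \textbf{7}, e8 (2019).

\bibitem{ES} Erd\H{o}s, L., Schr\"oder, D., Phase transition in the density of states of quantum spin glasses, Math. Phys. Anal. Geom. \textbf{17} (2014).

\bibitem{FM} Fan, Z., Ma, R., Kronecker-product random matrices and a matrix least squares problem, arXiv:2406.00961.

\bibitem{FW} French, J. B., Wong, S. S. M., Validity of random matrix theories for many-particle systems, Phys. Lett. B \textbf{33} (1970).

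\bibitem{GHW} Guionnet, A., Huang, J., Wang, X., Bulk universality for polynomials of Wigner matrices, arXiv:2612.10014.

\bibitem{HL} Huang, J., Landon, B., Rigidity and a mesoscopic central limit theorem for Dyson Brownian motion for general $\beta$ and potentials, Probab. Theory Relat. Fields \textbf{175} (2019).

\bibitem{KO} Kawamoto, Y., Osada, H., Dynamical bulk scaling limit of Gaussian unitary ensembles and stochastic differential equation gaps, J. Theoret. Probab. \textbf{32} (2019), doi:10.1007/s10959-018-0816-2.

\bibitem{KLW} Keating, J. P., Linden, N., Wells, H. J., Random matrices and quantum spin chains, Markov Process. Related Fields \textbf{21} (2015).

\bibitem{ML} Morampudi, S. C., Laumann, C. R., Many-body systems with random spatially local interactions, Phys. Rev. B \textbf{100}, 245152 (2019).

\bibitem{Simon} Simon, B., Trace Ideals and Their Applications, 2nd ed., Amer. Math. Soc. (2005).

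\bibitem{SW} von Soosten, P., Warzel, S., Random characteristics for Wigner matrices, Electron. Commun. Probab. \textbf{24} (2019).

\bibitem{Tropp} Tropp, J. A., Freedman's inequality for matrix martingales, Electron. Commun. Probab. \textbf{16} (2011).

\end{thebibliography}
\end{document}
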